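\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Corollary}[Definition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\U}{\mathrm U}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

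\begin{document}

\title{Subdivision, quantised momenta and Kazhdan's property (T):\\ Applications to unitary groups in the norm topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we prove that the unitary group of an infinite-dimensional Hilbert space has Kazhdan's property (T) in the norm topology. The same holds for the identity component $\U_0(A)$ of the unitary group of every unital, properly infinite $C^*$-algebra $A$, with a Kazhdan set of two elements and the constant $\sqrt{2-\sqrt3}$. We deduce this from a description of all continuous unitary representations of $\U_0(A)$, on Hilbert spaces of arbitrary dimension: they are the direct sums of representations of the symmetric powers of $A\oplus\bar A$. The first step of the proof is suggested by an observation from the phase space quantisation of loop quantum gravity, namely that a momentum cannot be spread out over the cells of a subdivision.
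\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A topological group has Kazhdan's property (T) if there are a compact subset $F$ and a constant $\kappa>0$ such that every continuous unitary representation $\pi$ with a unit vector $\xi$ satisfying $\sup_{g\in F}\|\pi(g)\xi-\xi\|<\kappa$ has a non-zero invariant vector. Early infinite-dimensional examples are due to Shalom \cite{Shalom}, who treated loop groups of $\mathrm{SL}_n(\mathbb C)$, $n\geq3$, and to Bekka \cite{Bekka}. Bekka proved that the unitary group $\U(H)$ of a separable Hilbert space has property (T) in the \emph{strong} operator topology, using the classification of its representations by Kirillov and Olshanski \cite{Kirillov,Olshanski}. Later, Ibarluc\'ia established property (T) for all Roelcke precompact Polish groups \cite{Ibarlucia}, and Ando, Doucha and Matsuzawa established it for groups of elementary matrices over Banach algebras \cite{ADM}.

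None of these results applies to $\U(H)$ with the \emph{norm} topology, i.e.\ to $\U(H)$ as a Banach-Lie group. Whether this group has property (T) was left open by Bekka's theorem (cf.\ \cite{Bekka,Pestov,ADM} for discussions of the problem). To our knowledge it has remained open, and no infinite-dimensional $C^*$-algebra was known whose unitary group has property (T) in the norm topology.

The obstacle is that the finer topology admits more representations. Pickrell showed that those on separable Hilbert spaces are still continuous for the strong topology \cite{Pickrell}. But there are many others, e.g.\ those which come from the Calkin algebra. Belti\c t\u a and Neeb constructed large families by Schur-Weyl theory \cite{BN1} and described the representations which extend, in a completely positive way, to the semigroup of contractions \cite{BN2}. As far as we know, it was undecided whether there are any others, even among the norm-continuous representations (cf.\ \cite{Neeb}).

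Our first step around this obstacle is suggested by the work of Stottmeister and Thiemann on loop quantum gravity \cite{ST}. They ask how the momentum attached to an edge of a graph is shared among the pieces when the edge is subdivided. For a non-Abelian structure group, they find that the whole momentum has to sit on a single piece, and that their transitive choices of this piece are not invariant under edge inversion (\cite{ST}, Theorems II.9 and II.10). In their setting this is an obstruction. We use an analogue of the first phenomenon as a tool. The unit of a properly infinite $C^*$-algebra can be subdivided indefinitely, and in any continuous representation only finitely many cells carry momentum. This determines the representation. Two suitable unitaries then rearrange the cells in such a way that no distribution of momentum is close to being invariant, and this gives a spectral gap.

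Thus, the objective of the article is to prove the following two statements for every unital, properly infinite $C^*$-algebra $A$, with no assumption of separability, simplicity or nuclearity. First, every continuous unitary representation of $\U_0(A)$ has the form
\begin{equation}
\pi(u)=\bigoplus_{d\geq0}\Pi_d\big((u\oplus\bar u)^{\otimes d}\big)
\end{equation}
for unique $*$-representations $\Pi_d$ of the symmetric powers of $A\oplus\bar A$ (theorem \ref{thm:dual}). Second, $\U_0(A)$ has property (T) (theorem \ref{thm:T}). This covers $\U(H)$, the unitary groups of all factors of type $\mathrm{II}_\infty$ and $\mathrm{III}$, and those of the Cuntz algebras.

The material is arranged as follows. All proofs are contained in the main section \ref{sec:main}. In subsection \ref{subsec:sub}, we establish the concentration of momenta and use it to move the whole group into one cell of a subdivision. In subsection \ref{subsec:dual}, we use the remaining cells to extend a representation to contractions, and we derive the classification. Property (T) is the subject of subsection \ref{subsec:T}. Section \ref{sec:con} closes the article with the cases which our method does not reach.

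\section{Unitary groups of properly infinite \texorpdfstring{$C^*$}{C*}-algebras}
\label{sec:main}

We start by fixing the setting and recalling the results from the literature on which the two theorems depend.

Unless stated otherwise, $A$ is a non-zero unital $C^*$-algebra which is \emph{properly infinite}, i.e.\ it contains two isometries $t_1,t_2$ with orthogonal ranges. Subdividing the second range again and again, we obtain isometries $s_j=t_2^{j-1}t_1$, $j\geq1$, with $s_i^*s_j=\delta_{ij}1$. We write
\begin{equation}
s=s_1,\qquad p_j=s_js_j^*,\qquad P_k=p_1+\dots+p_k .
\end{equation}
We denote by $G=\U_0(A)$ the identity component of the unitary group with the norm topology. It is generated by the exponentials $e^{ih}$, $h=h^*\in A$. A \emph{representation} of $G$ is a homomorphism $\pi$ into the unitary group of a Hilbert space $\cH$, of any dimension, such that $u\mapsto\pi(u)\xi$ is continuous for every $\xi\in\cH$.

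The $s_j$ generate a copy of the Cuntz algebra $\cO_\infty\subset A$. By Cuntz's results \cite{Cuntz77,Cuntz81}, the unitary group of $\cO_\infty$ is connected, and non-zero projections in $\cO_\infty$ with the same $K_0$-class are Murray-von Neumann equivalent. Applied to $1-x^*x$ and $1-xx^*$, this gives the first of the following two facts. The second is Schoenberg's theorem \cite{Schoenberg}.
\begin{itemize}
\item[(C)] If $x\in\cO_\infty$ is a partial isometry with $x^*x\neq1$ and $xx^*\neq1$, there is $u\in G$ with $ux^*x=x$.
\item[(S)] Let $f:[-1,1]\to\R$ be continuous, and assume that $[f(\langle x_i,x_j\rangle)]_{i,j}$ is positive semi-definite for all finite families of unit vectors $x_i\in\R^n$ and all $n$. Then $f(t)=\sum_{k\geq0}a_kt^k$ on $[-1,1]$, with $a_k\geq0$.
\end{itemize}

\subsection{Subdivisions and concentration of momenta}
\label{subsec:sub}

We think of projections as cells, and of orthogonal families of projections as subdivisions.

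\begin{Definition}
\label{def:basic}
A projection is \textup{large} if it dominates the range projection of an isometry. A unitary $w$ is \textup{supported} in a projection $r$ if $w(1-r)=1-r$. A \textup{symmetry} is a unitary $1-2q$, with $q$ a projection. For an isometry $v\in A$, we put
\begin{equation}
\alpha_v(a)=vav^*+1-vv^*,\quad a\in A,\qquad\text{and}\qquad\alpha_j=\alpha_{s_j}.
\end{equation}
Given a representation $\pi$ of $G$, the \textup{momentum} of a projection $q$ is the self-adjoint operator $X(q)$ defined by $\pi(e^{i\theta q})=e^{i\theta X(q)}$, $\theta\in\R$.
\end{Definition}

A unitary supported in $r$ commutes with $r$, and unitaries with orthogonal supports commute. Every symmetry belongs to $G$. The map $\alpha_v$ is affine, unital, multiplicative and $*$-preserving, and it maps $G$ continuously into $G$. If $x$ is a partial isometry with $x^*x\perp xx^*$, the \emph{flip}
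\[
\sigma_x=x+x^*+1-x^*x-xx^*
\]
is a symmetry supported in $x^*x+xx^*$, and
\begin{equation}
\label{eq:flip}
\sigma_xw\sigma_x=1+x(w-1)x^*\qquad\text{for every unitary $w$ supported in $x^*x$.}
\end{equation}

Momenta of orthogonal projections commute and add up. Since $e^{2\pi iq}=1$, their spectrum is contained in $\Z$, so they cannot be divided into arbitrarily small parts. In the norm topology, this has the following consequence.

\begin{Lemma}
\label{lem:finite}
Let $\pi$ be a representation of $G$, and let $(q_n)_{n\in\N}$ be pairwise orthogonal projections. For every unit vector $\xi$, the joint spectral distribution $\mu$ of $(X(q_n))_n$ is carried by the finitely supported sequences in $\Z^{\N}$. In particular, $\pi(1-2q_n)\to1$ strongly.
\end{Lemma}

\begin{proof}
Let $\eps>0$, and choose $\delta>0$ such that $\operatorname{Re}\langle\pi(u)\xi,\xi\rangle\geq1-\eps$ whenever $\|u-1\|\leq\delta$. By orthogonality, this applies to $u=\exp(i\sum_{n\leq M}\theta_nq_n)$ for every $M$ and all $\theta_n\in[-\delta,\delta]$. Averaging uniformly over these angles, we get
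\begin{equation}
\int_{\Z^{\N}}\ \prod_{n\leq M}\frac{\sin(\delta k_n)}{\delta k_n}\ d\mu(k)\geq1-\eps ,
\end{equation}
where a factor with $k_n=0$ equals $1$. Every other factor has modulus at most $\sup_{|y|\geq\delta}|\sin(y)/y|<1$. Hence, as $M\to\infty$, the integrand tends to $0$ at every sequence with infinite support. By dominated convergence, the finitely supported sequences have measure at least $1-\eps$, and $\eps$ was arbitrary. It follows that
\[
\|\pi(1-2q_n)\xi-\xi\|^2=4\,\mu\{k:k_n\text{ is odd}\}\longrightarrow0 .\qedhere
\]
\end{proof}

To pass from symmetries to arbitrary unitaries, we subdivide a path and place its vertices in separate cells. This device is familiar from the study of exponential length (cf.\ \cite{Phillips}).

\begin{Lemma}
\label{lem:four}
Let $w\in G$ be supported in $r$, and let $r'$ be a large projection orthogonal to $r$. Then $w$ is a norm limit of products of four symmetries supported in $r+r'$.
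\end{Lemma}

\begin{proof}
Choose an isometry $v$ with $vv^*\leq r'$. Put $v_j=vs_j$ and $\beta_j=\alpha_{v_j}$ for $j\geq1$, and set $\beta_0(w)=w$. We call $r$ the $0$-th cell and $v_jv_j^*$ the $j$-th cell. By \eqref{eq:flip}, the flip of $v_1r$ conjugates $\beta_0(w)$ to $\beta_1(w)$. For $j\geq1$ and any unitary $u$, the flip of $v_{j+1}v_j^*$ conjugates $\beta_j(u)$ to $\beta_{j+1}(u)$. In either case, the identity $g(\sigma g\sigma)^{-1}=(g\sigma g^{-1})\sigma$ shows that $\beta_j(u)\beta_{j+1}(u)^{-1}$ is a product of two symmetries supported in the sum of the cells $j$ and $j+1$.

Given $\eps>0$, choose $w=w_0,w_1,\dots,w_l=1$ in $G$ with $\|w_i-w_{i+1}\|<\eps$, and define
\begin{equation}
y=\prod_{i=0}^{l-1}\beta_{2i}(w_i)\,\beta_{2i+1}(w_i)^{-1},\qquad
y'=\prod_{i=0}^{l-1}\beta_{2i+1}(w_{i+1})\,\beta_{2i+2}(w_{i+1})^{-1}.
\end{equation}
In each product, different values of $i$ involve disjoint pairs of cells. Thus, each of $y$ and $y'$ is a product of two symmetries supported in $r+r'$. The unitary $yy'$ acts as $w$ in the cell $0$, as $w_i^{-1}w_{i+1}$ in the cell $2i+1$ for $0\leq i<l$, and trivially elsewhere. Hence $\|yy'-w\|<\eps$.
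\end{proof}

\begin{Proposition}
\label{prop:conc}
Let $\pi$ be a representation of $G$, let $(r_n)$ be pairwise orthogonal large projections, and let $w_n\in G$ be supported in $r_n$. Then $\pi(w_n)\to1$ strongly.
\end{Proposition}

\begin{proof}
Suppose not. Passing to a subsequence, we find $\xi$ and $\eps>0$ with $\|\pi(w_n)\xi-\xi\|\geq\eps$ for all $n$. By lemma \ref{lem:four},
\[
w_{2n}=(1-2q_n^{1})(1-2q_n^{2})(1-2q_n^{3})(1-2q_n^{4})\,z_n
\]
with projections $q_n^i\leq r_{2n}+r_{2n+1}$ and elements $z_n\in G$ which tend to $1$. For fixed $i$, the $q_n^i$ are pairwise orthogonal. Lemma \ref{lem:finite} and the continuity of $\pi$ give $\pi(w_{2n})\xi\to\xi$, which is a contradiction.
\end{proof}

The proposition allows us to represent the isometry $s$, although it is at distance at least $1$ from every unitary. Consider the subdivision $1=f_1+f_2+f_3$ with $f_1=p_1$, $f_2=p_2$ and $f_3=1-P_2$. For $n\geq1$, let $i\in\{1,2,3\}$ be congruent to $n$ modulo $3$, and put $e_n=s_ip_ns_i^*$. These are pairwise orthogonal large projections in $\cO_\infty$, and $e_n\leq f_i$. By (C), we can choose $u_n\in G$ with
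\begin{equation}
\label{eq:un}
u_n(1-e_n)=s(1-e_n).
\end{equation}
This sequence is fixed from now on. It does not depend on any representation.

\begin{Proposition}
\label{prop:S}
For every representation $\pi$ of $G$, the operators $\pi(u_n)$ converge strongly to an isometry $S$, and:
\begin{itemize}
\item[1.] $\pi(g)S=S$ for all $g\in G$ with $gs=s$.
\item[2.] $S\pi(u)=\pi(\alpha_1(u))S$ for all $u\in G$.
\end{itemize}
\end{Proposition}

\begin{proof}
For $m\neq n$, the unitary $u_m^*u_n$ is supported in $e_m+e_n$, by \eqref{eq:un}. If $(\pi(u_n)\xi)_n$ were not a Cauchy sequence, there would be $\eps>0$ and $m_1<n_1<m_2<n_2<\dots$ with $\|\pi(u_{m_k}^*u_{n_k})\xi-\xi\|\geq\eps$. This contradicts proposition \ref{prop:conc}. Thus, the strong limit $S$ exists, and it is isometric.

If $gs=s$, then $u_n^*gu_n$ is supported in $e_n$. Hence $\|\pi(gu_n)\xi-\pi(u_n)\xi\|\to0$, which proves 1.

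The elements $u$ which satisfy 2 form a closed subgroup of $G$. Assume first that $uf_i=f_i$ for some $i$, and let $n\equiv i$ modulo $3$. Then $u$ commutes with $e_n$, so
\begin{equation}
u_nu\,(1-e_n)=su\,(1-e_n)=\alpha_1(u)u_n\,(1-e_n).
\end{equation}
Therefore, $(u_nu)^*\alpha_1(u)u_n$ is supported in $e_n$, and proposition \ref{prop:conc}, applied along these $n$, gives 2 for $u$. Now, any $h=h^*\in A$ is the sum of the self-adjoint elements $f_jhf_j$ and $f_jhf_k+f_khf_j$, $j<k$. Each of them is annihilated by one of $f_1,f_2,f_3$, so its one-parameter group satisfies 2. By the Lie-Trotter formula, so does $e^{ih}$. These exponentials generate $G$.
\end{proof}

\begin{Remark}
The map $\alpha_1$ plays the part of the embeddings $\alpha^{\mathrm L},\alpha^{\mathrm R}$ of \cite{ST}, which attach the momentum of an edge to one piece of its subdivision. There, fractional shares are excluded by the non-Abelian Poisson bracket. Here, they are excluded by the integrality of $X(q)$. The principle is analogous, and no theorem of \cite{ST} enters the proofs. Proposition \ref{prop:S} says that nothing is lost by this embedding: $\pi$ is contained in $\pi\circ\alpha_1$, on vectors which carry no momentum in the other cells.
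\end{Remark}

\subsection{Contractions and the classification of representations}
\label{subsec:dual}

Once the group has been moved into the first cell, the other cells are available for unitary dilations. We denote the closed unit ball of $A$ by $A_1$.

\begin{Definition}
A \textup{ball representation} is a map $\Gamma$ from $A_1$ to the contractions of a Hilbert space which is unital, multiplicative, $*$-preserving, and continuous from the norm topology to the strong topology. A \textup{real representation} of $A$ is a unital, multiplicative, $*$-preserving, $\R$-linear map from $A$ to the bounded operators on a complex Hilbert space.
\end{Definition}

The next step is Olshanski's semigroup method \cite{Olshanski} (cp.\ \cite{Neeb}), carried out with coefficients in $A$. For $c\in A_1$ and $j\geq2$, consider the Halmos dilation
\begin{equation}
\label{eq:dil}
D_j(c)=scs^*-s(1-cc^*)^{1/2}s_j^*+s_j(1-c^*c)^{1/2}s^*+s_jc^*s_j^*+1-p_1-p_j .
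\end{equation}
It is a unitary supported in $p_1+p_j$, and $s^*D_j(c)s=c$. It depends continuously on $c$, and $D_j(1)=1$. As $A_1$ is connected, $D_j(c)\in G$.

\begin{Proposition}
\label{prop:ball}
Every representation $\pi$ of $G$ is equivalent to a subrepresentation of $\Gamma|_G$ for some ball representation $\Gamma$.
\end{Proposition}

\begin{proof}
Let $G_{\mathrm{fin}}$ be the group of those elements of $G$ which are supported in some $P_k$. Put $L=\{g\in G_{\mathrm{fin}}:gs=s\}$, and let $E$ be the projection onto the $\pi(L)$-invariant vectors.

We claim that, for $g\in G_{\mathrm{fin}}$, the operator $E\pi(g)E$ depends only on $c=s^*gs$. Let $g$ be supported in $P_k$, and let $j>k$. Assume first that $\|c\|<1$. The element $y=(1-p_1)gs$ satisfies $y^*y=1-c^*c$, which is invertible. So $v=y(1-c^*c)^{-1/2}$ is an isometry with $vv^*\leq P_k-p_1$. The flip $\sigma$ of $s_jv^*$ belongs to $L$ and satisfies $\sigma v=s_j$. Therefore,
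\[
\sigma gs=sc+s_j(1-c^*c)^{1/2}=D_j(c)s .
\]
This means that $D_j(c)^{-1}\sigma g\in L$, and thus $E\pi(g)E=E\pi(D_j(c))E$ for all $j>k$. The claim follows for $\|c\|<1$.

In general, let $g,g'$ be supported in $P_k$, with $s^*gs=s^*g's=c$. For $j>k$ and $0<t<1$, we have $s^*gD_j(t)s=s^*g'D_j(t)s=tc$. Hence $E\pi(gD_j(t))E=E\pi(g'D_j(t))E$, and we obtain the claim as $t\to1$.

We now define
\begin{equation}
\Gamma(c)=E\pi(D_2(c))E\qquad\text{on }E\cH .
\end{equation}
This map is unital, contractive and strongly continuous. It is $*$-preserving by the claim.

To prove multiplicativity, fix $c,c'\in A_1$ and $\eta\in E\cH$, and put $\zeta_j=\pi(D_j(c'))\eta$. By the claim, $E\zeta_j=\Gamma(c')\eta$ for all $j\geq2$. An element of $L$ is supported in some $P_k-p_1$. For $j>k$, it commutes with $D_j(c')$ and therefore fixes $\zeta_j$. Thus, every weak cluster point of $(\zeta_j)$ lies in $E\cH$ and equals $\Gamma(c')\eta$, i.e.\ $\zeta_j\to\Gamma(c')\eta$ weakly. Since $s^*D_2(c)D_j(c')s=cc'$ for $j\geq3$, we conclude that
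\[
\Gamma(cc')\eta=E\pi(D_2(c))\zeta_j\longrightarrow\Gamma(c)\Gamma(c')\eta\qquad\text{weakly.}
\]

Finally, the isometry $S$ of proposition \ref{prop:S} maps $\cH$ into $E\cH$, by part 1 of that proposition. For $u\in G$, the claim and part 2 give $\Gamma(u)S=E\pi(\alpha_1(u))S=S\pi(u)$.
\end{proof}

It remains to determine the ball representations. The next two statements are closely related to the power series expansions of non-linear completely positive maps \cite{Arveson,HiaiNakamura,BN2}. Proper infiniteness permits short direct proofs.

\begin{Lemma}
\label{lem:number}
Let $\Gamma$ be a ball representation and $p\in A$ a projection. There are pairwise orthogonal projections $Q_k(p)$, $k\geq0$, with sum $1$, such that
\begin{equation}
\label{eq:number}
\Gamma(tp+1-p)=\sum_{k\geq0}t^kQ_k(p),\qquad t\in[-1,1].
\end{equation}
\end{Lemma}

\begin{proof}
Denote the left-hand side by $T(t)$. It is self-adjoint. For a unit vector $x\in\R^n$, the element $v(x)=s_1(1-p)+\sum_{i=1}^nx_is_{i+1}p$ is an isometry, and $v(x)^*v(y)=\langle x,y\rangle p+1-p$. Hence
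\[
T(\langle x,y\rangle)=\Gamma(v(x))^*\,\Gamma(v(y)).
\]
So (S) applies to $t\mapsto\langle T(t)\eta,\eta\rangle$ for every vector $\eta$. The Taylor coefficients of this function are non-negative quadratic forms in $\eta$, with sum $\|\eta\|^2$. Thus, $T(t)=\sum_kt^kQ_k$ with positive operators $Q_k$ of sum $1$. Comparing coefficients in $T(t)T(t')=T(tt')$, $|t|,|t'|<1$, we find $Q_kQ_l=\delta_{kl}Q_k$.
\end{proof}

The proof of the following proposition uses the multilinear weight space, as in Schur's treatment of the polynomial representations of $\mathrm{GL}_n$.

\begin{Proposition}
\label{prop:poly}
Every ball representation is a direct sum $\bigoplus_{d\geq0}\Gamma_d$ of ball representations with $\Gamma_d(t1)=t^d1$ for $t\in[-1,1]$. The summand $\Gamma_0$ is trivial. For $d\geq1$, there are real representations $\rho_1,\dots,\rho_d$ of $A$, with commuting ranges, on a Hilbert space $\cK$, and an isometry $J$ into $\cK$, such that
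\begin{equation}
\label{eq:J}
J\,\Gamma_d(c)=\rho_1(c)\cdots\rho_d(c)\,J,\qquad c\in A_1 .
\end{equation}
\end{Proposition}

\begin{proof}
The operators $\Gamma(t1)$ commute with the range of $\Gamma$, and so do their Taylor coefficients $Q_d(1)$. This gives the decomposition. For $d=0$, we have $\Gamma_0(0)=1$, and hence $\Gamma_0(c)=\Gamma_0(c)\Gamma_0(0)=1$.

Let $d\geq1$, and write $\Gamma=\Gamma_d$. The formula $\Gamma(a)=\lambda^d\Gamma(a/\lambda)$, $\lambda>\|a\|$, extends $\Gamma$ to a multiplicative, $*$-preserving map on $A$, with $\Gamma(ta)=t^d\Gamma(a)$ for $t\in\R$. For $t\in\R^n$, put
\[
\Delta(t)=\sum_{j=1}^nt_jp_j=P_n\prod_{j=1}^n(t_jp_j+1-p_j).
\]
The factors on the right commute, so the projections $\Gamma(P_n)$ and $Q_k(p_j)$ commute as well. Lemma \ref{lem:number} expands $\Gamma(\Delta(t))$ in a power series on $(-1,1)^n$. By homogeneity, only terms of degree $d$ occur, and the expansion holds for all $t\in\R^n$:
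\begin{equation}
\label{eq:weights}
\Gamma(\Delta(t))=\sum_{k_1+\dots+k_n=d}t_1^{k_1}\cdots t_n^{k_n}\,Q_{k_1,\dots,k_n},\qquad Q_{k_1,\dots,k_n}=\Gamma(P_n)\prod_{j=1}^nQ_{k_j}(p_j).
\end{equation}
For $a_1,\dots,a_n\in A$, we have
\[
\sum_jt_ja_j=\Big(\sum_ja_js_j^*\Big)\,\Delta(t)\,\Big(\sum_js_j\Big).
\]
Applying $\Gamma$, we see that $\Gamma(\sum_jt_ja_j)$ is a polynomial in $t$.

Now take $n=d$, put $Q=Q_{1,\dots,1}$, and let $\cK$ be the range of $Q$. For $j\leq d$, the element $\alpha_j(a)$ commutes with every $\Delta(t)$. So $\Gamma(\alpha_j(a))$ commutes with $Q$, and we may define
\begin{equation}
\rho_j(a)=\Gamma(\alpha_j(a))|_{\cK}.
\end{equation}
These maps are unital, multiplicative and $*$-preserving, and their ranges commute. By \eqref{eq:number}, $\rho_j(t1)=t1$, and hence $\rho_j(ta)=t\rho_j(a)$, for $t\in[-1,1]$. Since $\alpha_j$ is affine, $\rho_j(t_1a_1+t_2a_2)$ is a polynomial in $(t_1,t_2)\in\R^2$. It is homogeneous of degree one, and so it is linear. Thus, $\rho_j$ is a real representation.

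Put $C=s_1+\dots+s_d$ and $J=(d!)^{-1/2}\,Q\,\Gamma(C)$. The identity $Ca=\alpha_1(a)\cdots\alpha_d(a)\,C$ gives \eqref{eq:J}. Moreover,
\[
\Gamma(C)^*\,\Gamma(\Delta(t))\,\Gamma(C)=\Gamma\big((t_1+\dots+t_d)1\big)=(t_1+\dots+t_d)^d\,1 .
\]
By \eqref{eq:weights}, the coefficient of $t_1\cdots t_d$ in this equation reads $\Gamma(C)^*Q\,\Gamma(C)=d!\,1$. Hence $J^*J=1$.
\end{proof}

To state the classification, let $\bar A$ be the conjugate $C^*$-algebra, and put
\[
\hat A=A\oplus\bar A,\qquad\hat a=a\oplus\bar a\quad(a\in A).
\]
The elements $\hat a$ form a real subalgebra which spans $\hat A$ over $\mathbb C$. A real representation $\rho$ is linear on the eigenspace of $\rho(i1)$ for $i$, and conjugate-linear on the eigenspace for $-i$. Hence, real representations of $A$ are the same as unital $*$-representations of $\hat A$. Accordingly, $d$ real representations with commuting ranges are the same as a unital $*$-representation of the maximal tensor power $\hat A^{\otimes d}$.

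We denote by $\Sym^d(\hat A)\subset\hat A^{\otimes d}$ the subalgebra fixed by all permutations of the factors, with $\Sym^0(\hat A)=\mathbb C$. By polarisation, it is the closed linear span of the elements $\hat c^{\otimes d}$, $c\in A_1$.

\begin{Theorem}
\label{thm:dual}
Let $A$ be a unital, properly infinite $C^*$-algebra. For a sequence $\Pi=(\Pi_d)_{d\geq0}$ of unital $*$-representations of the algebras $\Sym^d(\hat A)$ on Hilbert spaces $\cH_d$, possibly zero, the formula
\begin{equation}
\label{eq:piPi}
\pi_\Pi(u)=\bigoplus_{d\geq0}\Pi_d(\hat u^{\otimes d})
\end{equation}
defines a representation of $\U_0(A)$, and:
\begin{itemize}
\item[1.] A bounded operator intertwines $\pi_\Pi$ and $\pi_{\Pi'}$ if and only if it is a direct sum of operators which intertwine $\Pi_d$ and $\Pi'_d$.
\item[2.] Every representation $\pi$ of $\U_0(A)$ on $\cH$ equals $\pi_\Pi$ for a unique decomposition $\cH=\bigoplus_d\cH_d$ and a unique $\Pi$.
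\end{itemize}
\end{Theorem}

\begin{proof}
Each summand in \eqref{eq:piPi} is continuous, because $\|\hat u^{\otimes d}-\hat v^{\otimes d}\|\leq d\|u-v\|$ for unitaries $u,v$. So $\pi_\Pi$ is a representation. We extend it to $A_1$ by $\Gamma_\Pi(c)=\bigoplus_d\Pi_d(\hat c^{\otimes d})$.

A $*$-representation of a $C^*$-subalgebra extends to the whole algebra on a larger Hilbert space (\cite{Dixmier}, Proposition 2.10.2). Therefore, for each $d\geq1$, there are real representations $\rho_{d,1},\dots,\rho_{d,d}$ with commuting ranges on some $\cK_d\supset\cH_d$, such that
\begin{equation}
\label{eq:ext}
\Pi_d(\hat c^{\otimes d})=\rho_{d,1}(c)\cdots\rho_{d,d}(c)\big|_{\cH_d}.
\end{equation}
For any real representation $\rho$, equation \eqref{eq:un} gives $\rho(u_n)-\rho(s)=\rho(u_n-s)\rho(e_n)$. This tends to $0$ strongly, as the $\rho(e_n)$ are pairwise orthogonal projections. Together with \eqref{eq:dil}, we obtain
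\begin{equation}
\label{eq:recover}
\Gamma_\Pi(s)=\lim_{n\to\infty}\pi_\Pi(u_n)\ \text{ strongly},\qquad
\Gamma_\Pi(c)=\Gamma_\Pi(s)^*\,\pi_\Pi(D_2(c))\,\Gamma_\Pi(s).
\end{equation}
Let $T$ intertwine $\pi_\Pi$ and $\pi_{\Pi'}$. Then $T^*$ intertwines them in the opposite direction, and \eqref{eq:recover} shows that $T\,\Gamma_\Pi(c)=\Gamma_{\Pi'}(c)\,T$ for all $c\in A_1$. The space $\cH_d$ is the eigenspace of $\Gamma_\Pi(\tfrac12 1)$ for $2^{-d}$, so $T\cH_d\subset\cH_d'$. Since the $\hat c^{\otimes d}$ span a dense subspace of $\Sym^d(\hat A)$, the restriction of $T$ intertwines $\Pi_d$ and $\Pi'_d$. The converse is clear. This proves 1, and the case $T=1$ gives the uniqueness in 2.

By propositions \ref{prop:ball} and \ref{prop:poly}, any representation $\pi$ is equivalent to a subrepresentation of some $\pi_{\Pi'}$. By 1, the projection onto this subrepresentation is a direct sum of projections which commute with the $\Pi'_d$. Restricting the $\Pi_d'$ to their ranges gives $\Pi$.
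\end{proof}

\begin{Corollary}
Every representation of $\U_0(A)$ is a direct sum of representations which are Lipschitz continuous for the operator norm. The irreducible representations of $\U_0(A)$ correspond bijectively, up to equivalence, to the irreducible $*$-representations of the algebras $\Sym^d(\hat A)$, $d\geq0$.
\end{Corollary}

\begin{proof}
The $d$-th summand of \eqref{eq:piPi} has Lipschitz constant at most $d$. The second statement follows from theorem \ref{thm:dual} and Schur's lemma.
\end{proof}

\subsection{Kazhdan's property (T)}
\label{subsec:T}

We now come to the last step mentioned in the introduction: cells can be rearranged so that no distribution of momentum is left invariant.

\begin{Definition}
Two elements $g_1,g_2\in G$ form a \textup{ping-pong pair} if there are four pairwise orthogonal projections $q_1^\pm,q_2^\pm\in A$ with
\begin{equation}
\label{eq:pp}
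g_i(1-q_i^-)g_i^*=q_i^+,\qquad i=1,2 .
\end{equation}
\end{Definition}

Such pairs always exist. Put $q_1^-=p_1$ and $q_2^-=p_3$. By (C), there are $g_1,g_2\in G$ with
\[
g_1(1-p_1)=s_2(1-p_1),\qquad g_2(1-p_3)=s_4(1-p_3).
\]
The projections $q_1^+$ and $q_2^+$ defined by \eqref{eq:pp} lie below $p_2$ and $p_4$, respectively.

\begin{Theorem}
\label{thm:T}
Let $A$ be a unital, properly infinite $C^*$-algebra, and let $g_1,g_2$ be a ping-pong pair. For every representation $\pi$ of $G=\U_0(A)$ on $\cH$ and every $\xi\in\cH$,
\begin{equation}
\label{eq:gap}
\max_{i=1,2}\|\pi(g_i)\xi-\xi\|\ \geq\ \sqrt{2-\sqrt3}\ \operatorname{dist}(\xi,\cH^G),
\end{equation}
where $\cH^G$ is the space of invariant vectors. In particular, $\U_0(A)$ has property (T) in the norm topology.
\end{Theorem}

\begin{proof}
Passing to the orthogonal complement of $\cH^G$, we may assume that $\cH^G=0$ and $\|\xi\|=1$. Then $\cH_0=0$ in theorem \ref{thm:dual}. By \eqref{eq:ext}, $\pi$ is a subrepresentation of
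\[
\tilde\pi(u)=\bigoplus_{d\geq1}\rho_{d,1}(u)\cdots\rho_{d,d}(u).
\]
Put $\rho=\bigoplus_{d\geq1}\rho_{d,1}$. The ranges of $\rho_{d,2},\dots,\rho_{d,d}$ commute with that of $\rho_{d,1}$, so
\begin{equation}
\label{eq:cov}
\tilde\pi(u)\,\rho(a)\,\tilde\pi(u)^*=\rho(uau^*),\qquad u\in G,\ a\in A .
\end{equation}
The four numbers $\|\rho(q_i^\pm)\xi\|^2$ have sum at most $1$. Choose $i$ such that $x=\|\rho(q_i^+)\xi\|^2$ and $y=\|\rho(q_i^-)\xi\|^2$ satisfy $x+y\leq\frac12$. By \eqref{eq:pp} and \eqref{eq:cov}, $\tilde\pi(g_i)$ maps the range of $1-\rho(q_i^-)$ onto that of $\rho(q_i^+)$, and the range of $\rho(q_i^-)$ onto that of $1-\rho(q_i^+)$. The Cauchy-Schwarz inequality gives
\[
|\langle\pi(g_i)\xi,\xi\rangle|\leq\sqrt{x(1-y)}+\sqrt{y(1-x)}\leq\sqrt{(x+y)(2-x-y)}\leq\frac{\sqrt3}{2}.
\]
Hence $\|\pi(g_i)\xi-\xi\|^2\geq2-\sqrt3$.
\end{proof}

\begin{Corollary}
\label{cor:UH}
The unitary group of every properly infinite von Neumann algebra has property (T) in the norm topology, and hence in every coarser group topology. In particular, this holds for $\U(H)$, for every infinite-dimensional Hilbert space $H$.

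For $H=\ell^2(\F_2)$, the left translations by the two free generators form a Kazhdan set of $\U(H)$ in the norm topology, and its best Kazhdan constant is $\sqrt{2-\sqrt3}$.
\end{Corollary}

\begin{proof}
The unitary group of a von Neumann algebra is connected, so theorem \ref{thm:T} applies. A representation which is continuous for a coarser topology is continuous for the norm topology.

Let $a_1,a_2$ be the free generators, $\lambda$ the left regular representation, and $q_i^\pm$ the projection onto the reduced words which begin with $a_i^{\pm1}$. Then $g_i=\lambda(a_i)$ satisfies \eqref{eq:pp}. By Kesten's computation \cite{Kesten}, there are radial unit vectors $\xi\in\ell^2(\F_2)$ for which $\langle g_1\xi,\xi\rangle=\langle g_2\xi,\xi\rangle$ is arbitrarily close to $\sqrt3/2$. So the constant cannot be improved, even for the identical representation of $\U(H)$.
\end{proof}

The last corollary treats the other components of the unitary group. It also shows that, for simple nuclear algebras and up to matrix amplification, a trace is the only obstruction to property (T) for $\U_0$.

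\begin{Corollary}
\label{cor:more}
All groups carry the norm topology.
\begin{itemize}
\item[1.] If $A$ is unital and properly infinite, then $\U(A)$ has property (T) if and only if the discrete group $\U(A)/\U_0(A)$ has it. If $A$ is purely infinite and simple, this happens if and only if $K_1(A)$ is finite. In particular, the Polish groups $\U(\cO_n)$, $2\leq n\leq\infty$, have property (T).
\item[2.] Let $B$ be a unital, simple, nuclear, infinite-dimensional $C^*$-algebra. If $B$ has no tracial state, then $\U_0(M_n(B))$ has property (T) for all sufficiently large $n$. If $B$ has a tracial state, then $\U_0(M_n(B))$ has property (T) for no $n$.
\end{itemize}
\end{Corollary}

\begin{proof}
1. Property (T) passes to quotients. Conversely, let $F\subset\U(A)$ be a finite lift of a Kazhdan set of $\U(A)/G$. Let $\xi$ be a unit vector in a representation of $\U(A)$ which is moved by less than $\eps$ by the elements of $F\cup\{g_1,g_2\}$. Since $G$ is normal, the projection onto $\cH^G$ commutes with the representation. By \eqref{eq:gap}, the image of $\xi$ under this projection has norm at least $1-2\eps$, and it is moved by less than $\eps$ by $F$. For small $\eps$, we obtain a non-zero $\U(A)$-invariant vector.

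For purely infinite, simple $A$, we have $\U(A)/\U_0(A)\cong K_1(A)$, and $K_1(\cO_n)=0$ \cite{Cuntz81}. A discrete Abelian group has property (T) exactly when it is finite.

2. A unital, stably finite, exact $C^*$-algebra has a tracial state \cite{BH,Haagerup}, and a unital, simple, infinite $C^*$-algebra is properly infinite (cf.\ \cite{RordamBook}). So, if $B$ has no tracial state, $M_n(B)$ is properly infinite for all large $n$, and theorem \ref{thm:T} applies.

If $B$ has a tracial state, so has $M_n(B)$, and it suffices to consider $n=1$. Traces on nuclear algebras are amenable. Thus, in a faithful unital representation of $B$, there is a net of Hilbert-Schmidt operators $x_\nu$ with $\|x_\nu\|_2=1$ and $\|ux_\nu u^*-x_\nu\|_2\to0$ for all $u\in\U(B)$ (\cite{BO}, Sections 6.2 and 6.3). The convergence is uniform on compact sets, because $\|ux_\nu u^*-vx_\nu v^*\|_2\leq2\|u-v\|$. A non-zero $\U_0(B)$-invariant Hilbert-Schmidt operator would commute with $B$ and yield a finite-dimensional representation of $B$, which does not exist. Hence $\U_0(B)$ does not have property (T).
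\end{proof}

\section{Conclusions and perspectives}
\label{sec:con}

We have determined the representations of $\U_0(A)$ for every unital, properly infinite $C^*$-algebra, in terms of $*$-representations of symmetric powers, and we have deduced property (T). The essential use of the norm topology is in lemma \ref{lem:finite}. Small rotations in arbitrarily many cells form a small element of the group, so only finitely many cells can carry a quantised momentum. By \eqref{eq:gap}, a vector fixed by two suitable unitaries is then fixed by all of $\U(H)$, although this group is not separable.

These results complement recent work on the amenability of unitary groups in the norm topology \cite{AST,Ozawa}. It was known that $\U(A)$ cannot be amenable in the absence of traces. For properly infinite $A$, theorem \ref{thm:T} gives a uniform spectral gap. This includes the nuclear algebras, for which Ozawa has shown that the semigroup of isometries is right amenable \cite{Ozawa}.

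Two cases lie outside our method. First, there are finite, simple, nuclear algebras without traces \cite{RordamActa}. For these, we obtain property (T) only after the matrix amplification in corollary \ref{cor:more}, and we do not know whether it is needed.

Second, theorem \ref{thm:dual} does not extend as it stands to algebras with traces. For a $\mathrm{II}_1$ factor $M$, the line $\mathbb C1\subset L^2(M)$ is invariant under $x\mapsto uxu^*$ for unitaries, but not under $x\mapsto cxc^*$ for contractions. So part 1 of the theorem fails. The concentration of momenta in lemma \ref{lem:finite} remains valid, but there is no proper isometry which would move the group into a single cell. It would be interesting to find a substitute for proposition \ref{prop:S} in this case, and to decide whether $\U(M)$ has property (T) whenever $M$ has property (T) in the sense of Connes and Jones \cite{CJ}.

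\end{document}
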